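\documentclass[10pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{reftheorem*}{Theorem}
\newtheorem*{refcor*}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Gb}{\overline{G}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sI}{\mathsf{I}}
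\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Confdim}{Confdim}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title[Boundary quotients, $\ell^p$--cohomology, and algebraic fibering]{Boundary quotients, $\ell^p$--cohomology, and virtual algebraic fibering of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every nontrivial equivariant Hausdorff quotient of the boundary of a hyperbolic group with connected fibers is a Bowditch boundary.

From this we derive a canonical decomposition of any non-elementary hyperbolic group, for each $p>1$. The maximal non-elementary finitely generated subgroups with vanishing first $\ell^p$--cohomology are quasiconvex and fall into finitely many conjugacy classes, and collapsing their limit sets leaves a space of dimension less than $p$. For $p=2$ these subgroups account for all higher $L^2$--Betti numbers. In particular, the first $L^2$--Betti number of a torsion-free hyperbolic group is an integer.

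It follows that a cubulated hyperbolic group virtually algebraically fibers whenever its boundary has no closed, totally disconnected separating set. This applies to all cubulated hyperbolic groups with Pontryagin sphere boundary. We also obtain a sharp vanishing range for the first $\ell^p$--cohomology of closed negatively curved manifolds without pinching, and a description of conformal dimension in terms of subgroups.
\end{abstract}
\maketitle

\section{Introduction}

This paper studies how the boundary of a hyperbolic group controls its algebraic fibrations. A group \emph{algebraically fibers} if it has an epimorphism to $\Z$ whose kernel is finitely generated. Cashen, Dani, Schreve, and Stark \cite{CDSS} found infinitely many quasi-isometry classes in each of two families of hyperbolic right-angled Coxeter groups: those with Pontryagin sphere boundary, and those of a given virtual cohomological dimension that virtually algebraically fiber. They asked which boundaries occur for hyperbolic groups that virtually algebraically fiber \cite[Question~1.3]{CDSS}.

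For a cubulated hyperbolic group $G$, theorems of Agol and Kielak make virtual algebraic fibering equivalent to $b_1^{(2)}(G)=0$. The examples in \cite{JNW,LMSSW,CDSS,IMN} fiber because of the way they are built. We instead describe the structure of an arbitrary hyperbolic group with $b_1^{(2)}(G)>0$, and read off what this forces on the boundary. The description needs neither a cubulation nor residual finiteness, and it holds for $\ell^p$--cohomology for every $p>1$.

\subsection{The structure theorem}
Call a subgroup $H$ of a hyperbolic group \emph{$p$--rigid} if it is finitely generated, is not virtually cyclic, and has $\ell^pH^1(H)=0$. For $p=2$ the last condition says $b_1^{(2)}(H)=0$.

\begin{reftheorem*}[Theorem~\ref{thm:structure}]
Let $G$ be a non-elementary hyperbolic group and let $1<p<\infty$.
\begin{enumerate}[1. ]
\item Every $p$--rigid subgroup lies in a unique maximal one. The maximal ones are quasiconvex, and their conjugacy classes are represented by a finite, possibly empty, almost malnormal collection $\cP_p$.
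\item If $G$ is not $p$--rigid, then the Bowditch boundary $\p(G,\cP_p)$ has topological dimension less than $p$, and $\p G$ is separated by a closed set of dimension less than $p-1$.
\item The $L^2$--Betti numbers of $G$ satisfy:
\[ b_1^{(2)}(G)=\sum_{P\in\cP_2}\chi(P)-\chi(G),\qquad b_k^{(2)}(G)=\sum_{P\in\cP_2}b_k^{(2)}(P)\quad\text{for }k\geq2 \]
In particular, $b_1^{(2)}(G)$ is rational, and it is an integer if $G$ is torsion-free.
\end{enumerate}
\end{reftheorem*}

For $p=2$, the existence and malnormality of maximal subgroups with vanishing first $L^2$--Betti number go back to Peterson and Thom \cite{PT}. Quasiconvexity, finiteness, and parts 2 and 3 are, to our knowledge, new for general hyperbolic groups. The integrality in part 3 is the value predicted by the Atiyah conjecture.

\begin{refcor*}[Corollary~\ref{cor:vanishing}]
Let $n\geq2$. If no closed set of dimension at most $n-2$ separates $\p G$, then $\ell^pH^1(G)=0$ for $1<p\leq n$.
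\end{refcor*}

This applies to the fundamental group of every closed negatively curved $(n+1)$--manifold, and real hyperbolic manifolds show that the range is sharp. Pansu's vanishing theorem \cite{Pan} gives a range that depends on the pinching of the curvature. The four-dimensional Singer conjecture, which amounts to $b_1^{(2)}=0$ for closed aspherical $4$--manifolds, was recently proved in \cite{OAI}. That result needs no hyperbolicity, whereas ours needs no Poincar\'e duality and covers all $p\leq n$.

\subsection{Algebraic fibrations and conformal dimension}

\begin{reftheorem*}[Theorem~\ref{thm:fibering}]
Let $G$ be a non-elementary cubulated hyperbolic group that does not virtually algebraically fiber. Then $G$ is hyperbolic relative to a collection of subgroups that do, with Bowditch boundary of dimension at most one, and $\p G$ is separated by a closed totally disconnected set.

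Consequently, a cubulated hyperbolic group virtually algebraically fibers if its boundary is a homogeneous continuum of dimension at least two, such as the Pontryagin sphere.
\end{reftheorem*}

Thus the first family of \cite{CDSS} is contained in the second. We do not list all boundaries of fibered groups, and in dimension one the homeomorphism type of the boundary does not decide fibering; see Remark~\ref{rem:menger}.

We also show that the Ahlfors regular conformal dimension of a connected boundary $\p G$ is the supremum of those $p$ for which $G$ has a quasiconvex $p$--rigid subgroup (Corollary~\ref{cor:confdim}).

\subsection{Quotients of the boundary}
Bourdon and Kleiner \cite{BK13,BK15}, building on \cite{BP,Bou}, studied the relation that identifies two boundary points when no continuous function of finite $p$--energy distinguishes them. They showed that its classes are connected. For Coxeter groups they used reflections to identify the nontrivial classes with limit sets of parabolic subgroups. For a general hyperbolic group, the difficulty is to exclude an uncountable lamination of the boundary by classes with trivial stabilizer. We do so for every relation with connected classes.

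\begin{reftheorem*}[Theorem~\ref{thm:monotone}]
Let $\sim$ be a closed $G$--invariant equivalence relation on $\p G$ with connected classes. The classes with more than one point form finitely many orbits. Each of them is the limit set of its stabilizer, and that stabilizer is quasiconvex.
\end{reftheorem*}

The proof adapts three classical ideas: the construction of Haar measure from Hall's marriage theorem \cite[Chapter~1]{MS}, the entropy criterion for random walks \cite{KV}, and mass transport toward a preferred direction \cite{Ada,BLPS}. It occupies Section~\ref{sec:monotone}. Section~\ref{sec:energy} shows that continuous functions detect all of $\ell^pH^1(G)$. Section~\ref{sec:structure} completes the structure theorem with a Whitney extension of cochains, and Section~\ref{sec:applications} gives the applications.

\subsection{Further questions}

\begin{question}
For a fixed hyperbolic group, does $\cP_p$ take only finitely many values as $p$ varies?
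\end{question}

Our proof uses that the convex hull of a continuum in $\p G$ branches at a definite rate. Flats have no such property.

\begin{question}
Is every finitely presented group with $b_1^{(2)}>0$ hyperbolic relative to a collection of proper subgroups?
\end{question}

\section{Preliminaries}

Throughout, $G$ is a non-elementary hyperbolic group with a fixed Cayley graph and word metric $d$, and $1<p<\infty$. We write $|x|=d(1,x)$, $B_n=\{x\in G:|x|\leq n\}$, and $(a|b)_x$ for the Gromov product.

\subsection{Hyperbolic geometry}
See \cite{CDP} for the following facts. For some $\epsilon>0$, the compactification $\Gb=G\cup\p G$ has a metric $\sigma$ such that $\sigma(a,b)$ is comparable to $e^{-\epsilon(a|b)_1}$ for $a\neq b$. Put $\sigma_x(a,b)=\sigma(x^{-1}a,x^{-1}b)$.

\begin{enumerate}
\item[(H1)] For each $R$ there is $N(R)$ such that, for all $a,b\in G$ and all $k$, at most $N(R)$ vertices $x$ satisfy $d(a,x)=k$ and $(a|b)_x\leq R$.
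\item[(H2)] A geodesic between $a,b\in G$ has $\sigma$--diameter at most a constant times $\sigma(a,b)$.
\item[(H3)] For each $K$ there is $K'$ with the following property. Let $\pi$ be a nearest point projection to a $K$--quasiconvex set $\Omega$. If $d(\pi(a),\pi(b))>K'$, then a geodesic from $a$ to $b$ passes within $K'$ of $\pi(a)$ and then of $\pi(b)$, and stays within $K'$ of $\Omega$ in between. In particular, $\pi$ is coarsely Lipschitz.
\end{enumerate}

The \emph{hull} $L_z$ of a closed set $z\subset\p G$ with more than one point is the set of vertices on bi-infinite geodesics with both endpoints in $z$. Hulls are uniformly quasiconvex, and the limit set of $L_z$ is $z$.

\begin{thm}[{\cite[Theorem~7.11]{Bow}, \cite{Tra}}]\label{thm:bowditch}
Let $\cP$ be a finite almost malnormal collection of infinite, proper, quasiconvex subgroups of $G$. Then $G$ is hyperbolic relative to $\cP$, and $\p(G,\cP)$ is obtained from $\p G$ by collapsing the limit set of each conjugate of each $P\in\cP$ to a point.
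\end{thm}

\subsection{Topological dimension}

\begin{lemma}\label{lem:dimension}
Let $X$ be a compact metric space, let $\mathcal F\subset C(X)$ be dense, and let $n\geq1$. If $(f_1,\dots,f_n)(X)$ is a null set in $\R^n$ for all $f_1,\dots,f_n\in\mathcal F$, then $\dim X\leq n-1$.
\end{lemma}
\begin{proof}
Given $n$ pairs of disjoint closed sets $(X_i,X_i')$, choose $f_i\in\mathcal F$ with $f_i<0$ on $X_i$ and $f_i>1$ on $X_i'$. Some $t\in(0,1)^n$ is not in the image of $(f_1,\dots,f_n)$. The sets $f_i^{-1}(t_i)$ separate the given pairs and have empty intersection. This is the partition criterion for dimension \cite[Theorem~1.7.9]{Eng}.
\end{proof}

\subsection{\texorpdfstring{$\ell^p$}{lp}--cohomology}
Let $H$ be a finitely generated group. The \emph{energy} $E(u)$ of $u\colon H\to\R$ is the sum of $|u(x)-u(y)|^p$ over the edges of a Cayley graph. Let $\cD_p(H)$ be the space of functions of finite energy. Then:
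\[ \ell^pH^1(H)=\cD_p(H)/(\ell^p(H)+\R) \]
If $H$ is nonamenable, then $\ell^2H^1(H)=0$ if and only if $b_1^{(2)}(H)=0$ \cite{BV}.

For $\Omega\subset G$, let $C^k(\Omega)$ be the Fr\'echet space of alternating functions $c\colon\Omega^{k+1}\to\R$ for which all of the following seminorms are finite:
\[ \|c\|_r=\Bigl(\sum_{\diam\{y_0,\dots,y_k\}\leq r}|c(y_0,\dots,y_k)|^p\Bigr)^{1/p} \]
The simplicial coboundary $\delta$ makes this a cochain complex. Let $\Hb^k(\Omega)$ be the space of cocycles modulo the closure of the coboundaries. Quasi-isometric embeddings induce maps on $\Hb^k$, and maps at bounded distance induce the same map. For a quasiconvex subgroup $P$, the space $\Hb^k(P)$ is the reduced cohomology of $P$ with coefficients in $\ell^p(P)$. See \cite{BR}.

When $p=2$, this space has von Neumann dimension $b_k^{(2)}(P)$. The alternating sum of these numbers is the Euler characteristic $\chi(P)$, which is rational, and is an integer if $P$ is torsion-free \cite[Chapter~6]{Luc}.

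\section{Quotients of the boundary with connected fibers}\label{sec:monotone}

This section is devoted to the following result.

\begin{thm}\label{thm:monotone}
Let $\sim$ be a $G$--invariant equivalence relation on $\p G$ that is closed in $\p G\times\p G$ and has connected classes. The classes with more than one point form finitely many orbits. Each such class $z$ is the limit set of its stabilizer $P_z$, which is quasiconvex. If there is more than one class, then $\p G/{\sim}$ is the Bowditch boundary of $G$ relative to the stabilizers of orbit representatives.
\end{thm}

The quotient $Z=\p G/{\sim}$ is compact and metrizable. Fix a metric $d_Z$ on it. Let $\cN\subset Z$ be the set of classes with more than one point, and define:
\[ \Lambda=\{z\in\cN: 1\in L_z\} \]
The set $\Lambda$ is compact, because $\sim$ is closed and the geodesics through $1$ form a compact space. We have $\cN=G\Lambda$, and $x\in L_z$ if and only if $x^{-1}z\in\Lambda$. We will show that $\Lambda$ is finite.

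\subsection{An invariant metric and a branching estimate}

\begin{lemma}\label{lem:metric}
There is a $G$--invariant metric $D$ on $\cN$ that induces the topology of $Z$ on $F\Lambda$, for every finite $F\subset G$. There is also a $G$--equivariant Borel map $\kappa$ from pairs of distinct points of $\cN$ to the space $\Prob(G)$ of probability measures on $G$.
\end{lemma}
\begin{proof}
The classes in $F\Lambda$ have $\sigma$--diameter at least some $c>0$. Suppose $g_n\to b\in\p G$ and $g_n^{-1}\to a\in\p G$. The maps $g_n$ converge to $b$ uniformly outside the $c/3$--ball about $a$, and each class in $F\Lambda$ has a point outside that ball. So $g_nF\Lambda$ shrinks to the class of $b$. It follows that the $d_Z$--diameter of $gF\Lambda$ tends to $0$ as $|g|\to\infty$.

In particular, the restrictions to $F\Lambda$ of the elements of $G$ are equicontinuous. Hence the metric $D(z,z')=\sup_{x\in G}d_Z(x^{-1}z,x^{-1}z')$ has the required properties. For $z\neq z'$ the supremum is attained on a nonempty finite set, and we let $\kappa(z,z')$ be the uniform measure on that set.
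\end{proof}

From now on, distances in $\cN$ refer to $D$. The next lemma is the only place where the classes need to be connected.

\begin{lemma}\label{lem:branching}
There are a finite symmetric set $S\subset G\setminus\{1\}$, subsets $T(w)\subset S$ for $w\in G$, and an integer $M\geq1$ such that for all $w\in G$:
\begin{enumerate}[1. ]
\item For each $z\in\Lambda$, at least $M$ elements $s\in T(w)$ satisfy $s^{-1}z\in\Lambda$.
\item At most $M-1$ elements $s\in S$ satisfy $s\in T(sw)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $c>0$ so that the endpoints of any bi-infinite geodesic through $1$ are at $\sigma$--distance at least $c$. Choose $R$ so that $\sigma(a,b)\geq c/8$ implies $(a|b)_1\leq R$. Put $M=N(R)+1$. For large $k$, let $S$ be the sphere of radius $k$ and let $T(w)=\{s\in S:(s|w)_1\leq R\}$. These are the steps that lead away from $w$. Since $(s|sw)_1=(1|w)_{s^{-1}}$, the second claim follows from (H1).

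Let $z\in\Lambda$, and let $\xi,\xi'\in z$ be the endpoints of a geodesic through $1$. We may assume $\sigma(\xi,w)\geq c/2$. Since $z$ is connected, it contains points $\zeta_1,\dots,\zeta_M$ with $\sigma(\xi,\zeta_j)=jc/4M$. A geodesic from $\xi'$ to $\zeta_j$ passes uniformly close to $1$. Its last vertex $s_j$ on $S$ lies in $L_z$ and satisfies $\sigma(s_j,\zeta_j)=O(e^{-\epsilon k})$. If $k$ is large, independently of $z$ and $w$, then the $s_j$ are distinct and $\sigma(s_j,w)\geq c/8$.
\end{proof}

Let $\cT$ be the finite family of sets that occur as some $T(w)$. For a finite Borel measure $m$ on $\Lambda$ and $s\in S$, let $m^s=m\wedge s_*m$ be the largest measure below both $m$ and $s_*m$. It is supported on $\Lambda\cap s\Lambda$. For a map $\beta\colon\Lambda\to\Prob(G)$ and $z\in\Lambda\cap s\Lambda$, put:
\[ \Delta_s\beta(z)=\|\beta_z-s_*\beta_{s^{-1}z}\|_{\ell^1} \]

\subsection{A random walk of zero entropy}

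We write $\sH$ for Shannon entropy and $\sI$ for mutual information.

\begin{lemma}\label{lem:entropy}
Let $m$ be a finite measure on $\Lambda$ without atoms, and let $\eta>0$. There is an $\ell^1$--continuous map $\beta\colon\Lambda\to\Prob(G)$ with $\int\Delta_s\beta\,dm^s<\eta$ for all $s\in S$.
\end{lemma}
\begin{proof}
We may assume that $m$ is a probability measure. Define a Markov chain $(z_i)$ on $\Lambda$, with $z_0$ distributed according to $m$. Given $z_i$, the step $s_{i+1}$ equals $s\in S$ with probability $\frac1{2|S|}\frac{dm^s}{dm}(z_i)$, and equals $1$ otherwise. Put $z_{i+1}=s_{i+1}^{-1}z_i$ and $g_j=s_1\cdots s_j$. Since $(s^{-1})_*m^s=m^{s^{-1}}$, the pairs $(z_0,s_1)$ and $(z_1,s_1^{-1})$ have the same law. So the chain is stationary and reversible, and $\sI(g_j;z_j)=\sI(g_j;z_0)$.

\smallskip
\emph{Step 1: $\sI(g_j;z_0)=o(j)$.}
Let $h=\sH(s_1\mid z_0)$ and $\tau>0$. Approximate the transition probabilities in measure by continuous ones, and mix in a small multiple of the uniform distribution. This gives a continuous, strictly positive family $q(\cdot\mid z)$ of distributions on $S\cup\{1\}$ with $\E[-\log q(s_1\mid z_0)]\leq h+\tau$. Choose $r>0$ so that each $\log q(s\mid\cdot)$ varies by at most $\tau$ on subsets of $\Lambda$ of diameter at most $r$. Partition $\Lambda$ into finitely many Borel sets of diameter at most $r$, and let $Q$ be the piece containing $z_0$.

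The point $z_i$ lies in $\Lambda\cap g_i^{-1}Q$, which has diameter at most $r$ because $D$ is invariant. Choose a point $\hat z_i$ of this set that depends only on $Q$ and $g_i$. By Gibbs' inequality and stationarity:
\[ \sH(s_{i+1}\mid Q,s_1,\dots,s_i)\leq\E[-\log q(s_{i+1}\mid\hat z_i)]\leq h+2\tau \]
On the other hand, $\sH(s_1,\dots,s_j\mid z_0)=jh$. Therefore $\sI(g_j;z_0)\leq\sI(s_1,\dots,s_j;z_0)\leq\sH(Q)+2\tau j$.

\smallskip
\emph{Step 2: $\sH(g_j)=o(j)$.}
Write $g=g_j$ and $z=z_0$. Let $z'$ be a second sample from the conditional law of $z$ given $g$, conditionally independent of $z$. As $g$ takes finitely many values and $m$ has no atoms, $z\neq z'$ almost surely. Given $g,z,z'$, sample $w\in G$ from $\kappa(z,z')$. The data processing inequality and conditional independence give:
\[ \sI(g;w)\leq\sI(g;z,z')\leq2\,\sI(g;z_0) \]
By equivariance, $g^{-1}w$ is a sample from $\kappa(g^{-1}z,g^{-1}z')$. The same reasoning gives $\sI(g;g^{-1}w)\leq2\,\sI(g;z_j)$. Both bounds are $o(j)$ by Step 1.

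Fix a geodesic $[1,x]$ for each $x\in G$. Let $v\in[1,g]$ be a coarse center of the triangle with vertices $1,g,w$, chosen as a function of $(g,w)$. Then $v$ is uniformly close to $[1,w]$, and $|v|=O(j)$. So $v$ has $O(j)$ possible values given $w$, and also $O(j)$ possible values given $g$. Hence:
\[ \sH(v)=\sH(v\mid w)+\sI(v;w)\leq\sH(v\mid w)+\sH(v\mid g)+\sI(g;w)=o(j) \]
Likewise, $g^{-1}v$ is uniformly close to $[1,g^{-1}w]$ and has length $O(j)$, so $\sH(g^{-1}v)=o(j)$. The elements $v$ and $g^{-1}v$ together determine $g$, which proves the claim.

\smallskip
\emph{Step 3.}
Let $\beta^j_z$ be the law of $g_j$ given $z_0=z$, and let $h_j=\sH(g_j\mid z_0)$. The law of $g_{j+1}$ given $z_0$ and $s_1$ is $(s_1)_*\beta^j_{z_1}$. So $\sI(s_1;g_{j+1}\mid z_0)=h_{j+1}-h_j$. By Step 2, this tends to $0$ along a subsequence. Along that subsequence, Pinsker's inequality gives:
\[ \E\,\|(s_1)_*\beta^j_{z_1}-\beta^{j+1}_{z_0}\|_{\ell^1}\to0 \]
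Given $z_0$, the event $s_1=1$ has probability at least $1/2$, so also $\E\|\beta^j_{z_0}-\beta^{j+1}_{z_0}\|_{\ell^1}\to0$. Together these show that $\int\Delta_s\beta^j\,dm^s\to0$ for every $s\in S$.

Each $\beta^j$ takes values in a finite-dimensional simplex, so it can be approximated in $L^1(m)$ by continuous maps. Since $m^s\leq m$ and $m^s\leq s_*m$, a close enough approximation has the required property.
\end{proof}

\subsection{Expanding measures}

\begin{defn}
The \emph{defect} of a finite measure $m$ on $\Lambda$ is the maximum, over $T\in\cT$, of the mass of the positive part of $Mm-\sum_{s\in T}m^s$. The measure is \emph{expanding} if its defect is zero.
\end{defn}

\begin{lemma}\label{lem:transport}
There is no sequence of probability measures $m_n$ on $\Lambda$ whose defects tend to $0$ and such that $m_n(\{z\})\to0$ for every $z\in\Lambda$.
\end{lemma}
\begin{proof}
Suppose there is one. We may assume that $m_n\to m$ weakly. Any weak limit of the measures $m_n^s$ is then bounded above by $m^s$. Given $\eta>0$, we first construct a Borel map $\beta\colon\Lambda\to\Prob(G)$ such that:
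\begin{equation}\label{eq:almost}
\limsup_{n\to\infty}\int\Delta_s\beta\,dm_n^s\leq7\eta\qquad\text{for all }s\in S
\end{equation}

Apply Lemma~\ref{lem:entropy} to the non-atomic part of $m$ to get a continuous map $\beta^0$. Choose a finite set $A\subset\Lambda$ such that the atoms of $m$ outside $A$ have total mass less than $\eta$. Then $m^s(A\triangle sA)<2\eta$. Choose $r>0$ so small that the closed $r$--balls about the points of $A\cup SA$ are disjoint, and that the closed $r$--neighborhood $F_s$ of $A\triangle sA$ has $m^s(F_s)<2\eta$ for all $s\in S$. Set $\beta_z=\kappa(z,a)$ if $0<D(z,a)<r$ for some $a\in A$, and $\beta_z=\beta^0_z$ otherwise.

Since $\kappa$ is equivariant, $\Delta_s\beta$ vanishes on the punctured open $r$--balls about the points of $A\cap sA$. It equals $\Delta_s\beta^0$ on the closed set $F_s'$ of points at distance at least $r$ from $A\cup sA$. Thus:
\[ \Delta_s\beta\leq2\cdot1_{A\cup sA}+2\cdot1_{F_s}+1_{F_s'}\,\Delta_s\beta^0 \]
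The integral of the first term against $m_n^s$ tends to $0$ by hypothesis. The other two terms are upper semicontinuous, so in the limit their integrals are bounded by their integrals against $m^s$. The second term contributes at most $4\eta$. The third contributes at most $\eta$ from the non-atomic part and $2\eta$ from the atomic part. This proves \eqref{eq:almost}.

Now we estimate the following quantity in two ways:
\[ J_n=\sum_{s\in S}\int\beta_z\{w:s\in T(w)\}\,dm_n^s(z) \]
Grouping the elements $w$ by the value of $T(w)$, and using that the defects tend to $0$, we get:
\[ J_n=\sum_{T\in\cT}\int\beta_z\{w:T(w)=T\}\,d\Bigl(\sum_{s\in T}m_n^s\Bigr)(z)\geq M-o(1) \]
On the other hand, replace $\beta_z$ by $s_*\beta_{s^{-1}z}$ and use $m_n^s\leq s_*m_n$:
\[ J_n\leq\int\sum_{s\in S}\beta_z\{w:s\in T(sw)\}\,dm_n(z)+\sum_{s\in S}\int\Delta_s\beta\,dm_n^s \]
By Lemma~\ref{lem:branching} and \eqref{eq:almost}, the right side is at most $M-1+7\eta|S|+o(1)$. For small $\eta$ this is a contradiction.
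\end{proof}

\begin{lemma}\label{lem:atoms}
There is a finite, possibly empty, set $A\subset\Lambda$ that supports every expanding measure, and there is an expanding measure $\alpha$ with $\alpha(\{a\})\geq1$ for all $a\in A$.
\end{lemma}
\begin{proof}
The non-atomic part of an expanding measure is expanding. It therefore vanishes, by Lemma~\ref{lem:transport} applied to a constant sequence. Since $m\mapsto m^s$ is homogeneous and superadditive, a convergent sum of positive multiples of expanding measures is expanding.

Let $A$ be the set of all atoms of expanding measures. It remains to show that $A$ is finite. If it is not, then some expanding measure $m$ has infinitely many atoms. For $\tau>0$, let $m_\tau$ be the atomic measure with weights $\min\{m(\{z\}),\tau\}$. This truncation does not decrease the ratio $\min\{m(\{z\}),m(\{z'\})\}/m(\{z\})$, so $m_\tau$ is expanding. Moreover $\tau/m_\tau(\Lambda)\to0$ as $\tau\to0$. After normalization, the measures $m_\tau$ contradict Lemma~\ref{lem:transport}.
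\end{proof}

\begin{prop}\label{prop:finite}
The set $\Lambda$ equals $A$. In particular, it is finite.
\end{prop}
\begin{proof}
Suppose $\Lambda\neq A$. For small $r>0$, the set $K$ of points of $\Lambda$ at distance at least $r$ from $A$ is compact and nonempty. Let $F_{s,r}$ be the closed $r$--neighborhood of $sA\setminus A$. If $z\in K$ and $s^{-1}z\in\Lambda\setminus K$, then $z\in F_{s,r}$.

For $\eta>0$, let $\Gamma\subset K$ be an $\eta$--separated set of maximal cardinality. For $s\in S$, the set $s^{-1}\Gamma\cap K$ is also $\eta$--separated. Every subset $Y$ of it has at least $|Y|$ points of $\Gamma$ at distance less than $\eta$, since otherwise exchanging those points for $Y$ would enlarge $\Gamma$. By Hall's marriage theorem, there is an injection $s^{-1}\Gamma\cap K\to\Gamma$ that moves points by less than $\eta$.

Take the uniform probability measure on $\Gamma$, along with its restriction to $s\Lambda$ for each $s\in S$. Let $\mu_r$ and $\theta_{s,r}$ be weak limits of these along a sequence $\eta\to0$. Lemma~\ref{lem:branching} and the injections above give:
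\begin{equation}\label{eq:hall}
\sum_{s\in T}\theta_{s,r}\geq M\mu_r\ \text{ for }T\in\cT,\qquad\theta_{s,r}\leq\mu_r,\qquad\theta_{s,r}\leq s_*\mu_r\ \text{ outside }F_{s,r}
\end{equation}
Next pass to weak limits $\mu$ and $\theta_s$ along a sequence $r\to0$. They satisfy \eqref{eq:hall} with $sA\setminus A$ in place of $F_{s,r}$.

We claim that $\theta_s+\alpha^s\leq(\mu+\alpha)^s$. Outside $sA\setminus A$, this follows from $\theta_s\leq\mu^s$. At a point of $sA\setminus A$ it holds because $\alpha^s$ vanishes there, $\theta_s\leq\mu$, and $s_*\alpha$ has mass at least $1$ there. Summing over $s\in T$ shows that $\mu+\alpha$ is expanding. By Lemma~\ref{lem:atoms}, $\mu$ is supported on $A$.

It follows that $\mu_r(F_{s,r})\to0$, so the defect of $\mu_r$ tends to $0$ by \eqref{eq:hall}. It also follows that $\mu_r(\{z\})\to0$ for $z\notin A$. Finally, $\mu_r(A)=0$ by construction. This contradicts Lemma~\ref{lem:transport}.
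\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:monotone}]
By Proposition~\ref{prop:finite}, $\cN=G\Lambda$ consists of finitely many orbits. For $z\in\cN$, the map $x\mapsto x^{-1}z$ induces an injection from $P_z\backslash L_z$ to $\Lambda$. So $P_z$ is at finite Hausdorff distance from $L_z$, and hence is quasiconvex with limit set $z$. Distinct classes are disjoint, so $P_z\cap P_{z'}$ is finite when $z\neq z'$. The stabilizers of orbit representatives therefore form an almost malnormal collection. They are proper subgroups if there is more than one class, and Theorem~\ref{thm:bowditch} applies.
\end{proof}

\section{Functions of finite energy}\label{sec:energy}

A function of finite energy need not extend continuously to $\p G$. In this section we approximate it by functions that do extend, with control on their oscillation. The mechanism is the one behind the continuity of monotone Sobolev functions: a maximum principle, combined with an estimate along paths.

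\begin{lemma}\label{lem:paths}
For each $R\geq0$ there is $C$ with the following property. For every $u\in\cD_p(G)$ there is $\rho\in\ell^p(G)$, with $\|\rho\|_p^p\leq CE(u)$, such that whenever $\gamma$ is an edge path between distinct vertices $a,b$ and $(a|b)_x\leq R$:
\[ \min_{y\in\gamma}|u(y)-u(x)|\leq\rho(x) \]
\end{lemma}
\begin{proof}
All constants depend only on $G$, $p$ and $R$. We have $\sigma_x(a,b)\geq c$ for some constant $c>0$, and we may assume $\sigma_x(a,1)\geq c/2$. Pick $t\in(0,c/4)$ uniformly at random. Let $y$ be the last vertex of $\gamma$ with $\sigma_x(a,y)\leq t$, and fix a geodesic $[x,y]$. Since $\sigma_x(y,1)\geq c/4$, there is a constant $R'$ such that every $v\in[x,y]$ satisfies $(v|1)_x\leq(y|1)_x\leq R'$.

Suppose $v\in[x,y]$ and $d(x,v)=k$. Both $y$ and its successor on $\gamma$ are within $\sigma_x$--distance $O(e^{-\epsilon k})$ of $v$, so $|\sigma_x(a,v)-t|=O(e^{-\epsilon k})$. The probability that $[x,y]$ contains a given vertex $v$ at distance $k$ from $x$ is thus at most $C_1e^{-\epsilon k}$. For fixed $k$ these probabilities sum to at most $1$.

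Let $\nabla(v)$ be the largest difference between $u(v)$ and the value of $u$ at a neighbor of $v$. By H\"older's inequality:
\[ \E|u(y)-u(x)|\leq\rho(x):=\sum_{k\geq0}(C_1e^{-\epsilon k})^{1/p}\Bigl(\sum_{\substack{d(x,v)=k\\(v|1)_x\leq R'}}\nabla(v)^p\Bigr)^{1/p} \]
By (H1), for fixed $k$ each $v$ occurs in the inner sum for at most $N(R')$ values of $x$. Minkowski's inequality gives the bound on $\|\rho\|_p$.
\end{proof}

\begin{defn}
The \emph{$R$--cone} at $x\in G$ is the set $\{y\in G:(y|1)_x\leq R\}$. For $f\colon G\to\R$, let $\omega_Rf(x)$ be the supremum of $|f(y)-f(x)|$ over this cone. The function $f$ is \emph{regular} if $\omega_Rf\in\ell^p(G)$ for every $R$. Let $\cA_p$ be the set of regular functions.
\end{defn}

A regular function is bounded and has finite energy. It extends continuously to $\Gb$, because for large $R$ the cone at each vertex of a ray from $1$ to $\xi$ contains all vertices near $\xi$. The set $\cA_p$ is an algebra that contains the constants and the finitely supported functions. It is closed under taking Lipschitz functions of finitely many of its elements. It is also $G$--invariant, since $g$ maps the $R$--cone at $x$ into the $(R+|g|)$--cone at $gx$.

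\begin{lemma}\label{lem:regular}
For $u\in\cD_p(G)$ and $n\geq0$ there is $f\in\cA_p$ with $f=u$ on $B_n$ and $E(f)\leq E(u)$.
\end{lemma}
\begin{proof}
Let $f$ minimize the energy among functions that agree with $u$ on $B_n$. It exists by pointwise compactness and Fatou's lemma. For each $t$, every component of the subgraph spanned by $\{f>t\}$ meets $B_n$. Otherwise, resetting $f$ to $t$ on that component would lower the energy. The same holds for $\{f<t\}$. In particular, $f$ is bounded.

Fix $R$, and let $\rho$ be given by Lemma~\ref{lem:paths} for $f$ and $R+n$. Suppose $|x|>R+2n$ and $y$ is in the $R$--cone at $x$. For $t<f(y)$ there is a path from $y$ to some $b\in B_n$ along which $f>t$. We have $(y|b)_x\leq R+n$, which also forces $y\neq b$. Hence $f(x)>t-\rho(x)$. Letting $t\to f(y)$, and arguing likewise for $-f$, gives $\omega_Rf(x)\leq\rho(x)$.
\end{proof}

For $\xi,\xi'\in\p G$, write $\xi\sim_p\xi'$ if $f(\xi)=f(\xi')$ for all $f\in\cA_p$. This is a closed $G$--invariant equivalence relation. From now on, $Z$, $\cN$ and $\Lambda$ refer to it. The next lemma is the analogue for regular functions of an observation of Bourdon and Kleiner.

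\begin{lemma}\label{lem:connected}
The classes of $\sim_p$ are connected.
\end{lemma}
\begin{proof}
Otherwise some class $z$ is covered by two open sets $U,U'\subset\Gb$ that have disjoint closures and both meet $z$. For each point outside $U\cup U'$, some regular function vanishes on $z$ but not at that point. By compactness and rescaling, there are finitely many such functions $f_i$ for which $f=\max\{0,1-\sum_i|f_i|\}$ vanishes outside $U\cup U'$. Note that $f=1$ on $z$.

For fixed $R$, the $\sigma$--diameter of the $R$--cone at $x$ tends to $0$ as $|x|\to\infty$. So on all but finitely many $R$--cones, the function $f\cdot1_U$ agrees either with $f$ or with $0$. It is therefore regular. But it is not constant on $z$.
\end{proof}

Thus Theorem~\ref{thm:monotone} applies to $\sim_p$. The classes also constrain the functions that are not regular.

\begin{prop}\label{prop:constant}
For $u\in\cD_p(G)$ and $z\in\cN$ there is $a\in\R$ such that $u-a\in\ell^p(L_z)$.
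\end{prop}
\begin{proof}
First let $f$ be regular, and let $\rho$ be given by Lemma~\ref{lem:paths} for $f$ and $R=0$. A vertex $x\in L_z$ lies on a geodesic with endpoints $\xi,\xi'\in z$. As $z$ is connected, it contains arbitrarily fine chains from $\xi$ to $\xi'$. Approximate the points of such a chain by vertices, taking the first and last on the given geodesic, and join consecutive vertices by geodesics. By (H2), the resulting paths lie in arbitrarily small neighborhoods of $z$. Since $f$ is continuous, Lemma~\ref{lem:paths} gives $|f(x)-f(z)|\leq\rho(x)$. Hence:
\[ \sum_{x\in L_z}|f(x)-f(z)|^p\leq CE(f) \]
Apply this to the functions $f_n$ obtained from $u$ by Lemma~\ref{lem:regular}. They converge to $u$ pointwise, so the numbers $f_n(z)$ are bounded. Let $a$ be a limit point of these numbers, and apply Fatou's lemma.
\end{proof}

\section{Extending cochains and the structure theorem}\label{sec:structure}

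We now turn to the main theorem.

\begin{thm}\label{thm:structure}
Let $G$ be a non-elementary hyperbolic group and let $1<p<\infty$.
\begin{enumerate}[1. ]
\item Every $p$--rigid subgroup lies in a unique maximal one. The maximal ones are quasiconvex, and their conjugacy classes are represented by a finite, possibly empty, almost malnormal collection $\cP_p$.
\item If $G$ is not $p$--rigid, then $\dim\p(G,\cP_p)<p$, and $\p G$ is separated by a closed, possibly empty, set of dimension less than $p-1$.
\item We have $b_1^{(2)}(G)=\sum_{P\in\cP_2}\chi(P)-\chi(G)$, and $b_k^{(2)}(G)=\sum_{P\in\cP_2}b_k^{(2)}(P)$ for $k\geq2$.
\end{enumerate}
\end{thm}

The maximal $p$--rigid subgroups will be the groups $P_z$ for $z\in\cN$. To compare their cohomology with that of $G$, we extend cochains from suitable subsets of $G$.

\subsection{Saturated sets}
For each $r$, the $r$--neighborhoods of hulls $L_z$ and $L_{z'}$ of distinct classes in $\cN$ intersect in a set of uniformly bounded diameter. Indeed, each such intersection is finite because $z\cap z'=\emptyset$. If it is nonempty, then after a translation both classes lie in the finite set $B_r\Lambda$.

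\begin{defn}
A nonempty set $\Omega\subset G$, with nearest point projection $\pi$, is \emph{$K$--saturated} if it is $K$--quasiconvex and every $z\in\cN$ satisfies $L_z\subset\Omega$ or $\diam\pi(L_z)\leq K$.
\end{defn}

Let $\Omega_n$ be the union of $B_n$ with the finitely many hulls $L_z$, $z\in\cN$, that meet it.

\begin{lemma}\label{lem:saturated}
There is $K$ such that all of the sets $L_z$ and $\Omega_n$ are $K$--saturated.
\end{lemma}
\begin{proof}
For $L_z$ this follows from (H3) and the bound on intersections. In the rest of the proof, ``near'' means within a distance that is independent of $n$.

Suppose $L_z$ contains a point $b\in B_n$, and let $a\in L_z$. Since the triangle with vertices $1,a,b$ is thin, the part of $[1,a]$ outside $B_n$ is near $L_z$. So every geodesic from $1$ to a point of $\Omega_n$ is near $\Omega_n$, and the sets $\Omega_n$ are uniformly quasiconvex.

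Now suppose that $L_{z'}$ misses $B_n$ and has a large projection to $\Omega_n$. By (H3), there is a long geodesic segment $[e,e']$ near both $L_{z'}$ and $\Omega_n$. Let $\ell$ be its length. After possibly exchanging $e$ and $e'$, thinness of the triangle $1,e,e'$ shows that a terminal segment $\gamma$ of $[1,e]$ of length $\ell/2$ is near $L_{z'}$. Since $L_{z'}$ misses $B_n$, only a bounded part of $\gamma$ lies in $B_n$. For large $\ell$, the point $e$ is therefore near some hull $L_z$ that meets $B_n$. By the previous paragraph, all but a bounded part of $\gamma$ is near $L_z$. As $z\neq z'$, this bounds $\ell$.
\end{proof}

\begin{lemma}\label{lem:partition}
For each $K$ there is $C$ with the following property. For every $K$--saturated set $\Omega$ there are functions $\varphi_y\colon G\to[0,1]$, for $y\in\Omega$, such that:
\begin{enumerate}[1. ]
\item $\sum_y\varphi_y=1$, and $\varphi_y(y)=1$ for all $y\in\Omega$.
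\item $\varphi_y(a)=0$ if $d(\pi(a),y)>C$.
\item $E(\varphi_y)\leq C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f_1,f_2,\dots$ be uniformly dense in $\cA_p$. We claim that there is $n$, depending only on $K$, such that:
\begin{equation}\label{eq:separate}
\max_{i\leq n}|f_i(a)-f_i(b)|\geq1/n
\end{equation}
whenever $\Omega$ is $K$--saturated, $\pi(a)=1$, and $|\pi(b)|>n$.

If not, take a counterexample $\Omega^{(n)},a_n,b_n$ for each $n$. Since $|\pi(b_n)|\leq2|b_n|$, a subsequence has $b_n\to\xi'\in\p G$ and $a_n\to\xi\in\Gb$. All regular functions agree at $\xi$ and $\xi'$, so $\xi\in\p G$ and $\xi\sim_p\xi'$. By (H3), the geodesics $[a_n,b_n]$ pass within $K'$ of $1$. A subsequence of them converges to a bi-infinite geodesic from $\xi$ to $\xi'$, which lies in $L_z$ for some $z\in\cN$.

Every $v\in[a_n,1]$ satisfies $d(v,\Omega^{(n)})=|v|$. So a fixed vertex far along the limit geodesic toward $\xi$ lies outside $\Omega^{(n)}$ for large $n$. In the other direction, any fixed segment far toward $\xi'$ is within $K'$ of $\Omega^{(n)}$ for large $n$. Thus $L_z$ is not contained in $\Omega^{(n)}$, and its projection has diameter greater than $K$. This contradiction proves the claim.

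Let $F=(f_1,\dots,f_n)$, and use the maximum norm on $\R^n$. For $y\in\Omega$ define:
\[ \psi_y(a)=\max\bigl\{0,\,1-n\dist\bigl(F(y^{-1}a),\,F(y^{-1}\pi^{-1}(y))\bigr)\bigr\} \]
These functions have uniformly bounded energy. The function $\psi_y$ equals $1$ on $\pi^{-1}(y)$. By \eqref{eq:separate} for $y^{-1}\Omega$, it vanishes where $d(\pi(a),y)>n$. Since $\pi$ is coarsely Lipschitz, the edges that meet the support of $\psi_y$ meet the supports of boundedly many other $\psi_{y'}$. Also $\sum_{y'}\psi_{y'}\geq1$. Hence the functions $\varphi_y=\psi_y/\sum_{y'}\psi_{y'}$ have uniformly bounded energy.

Finally, redefine $\varphi_y$ on $\Omega$ to be the indicator of $y$. This changes each $\varphi_y$ at boundedly many points.
\end{proof}

For an alternating function $c$ on $\Omega^{k+1}$, define its extension to $G^{k+1}$ by:
\[ \varphi^*c(a_0,\dots,a_k)=\sum_{y_0,\dots,y_k\in\Omega}\varphi_{y_0}(a_0)\cdots\varphi_{y_k}(a_k)\,c(y_0,\dots,y_k) \]
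The map $\varphi^*$ commutes with $\delta$, and $\varphi^*c$ restricts to $c$ on $\Omega$.

\begin{lemma}\label{lem:extension}
For $k\geq1$ and each $r$ there are $r'$ and $C$ such that $\|\varphi^*c\|_r\leq C\|c\|_{r'}$. The constants are uniform over all $K$--saturated sets.
\end{lemma}
\begin{proof}
Since $c$ is alternating, the sum is unchanged if we replace $\varphi_{y_1}(a_1)$ by $\varphi_{y_1}(a_1)-\varphi_{y_1}(a_0)$. If $(a_0,\dots,a_k)$ has diameter at most $r$, then there are boundedly many nonzero terms, and they involve tuples $(y_0,\dots,y_k)$ of diameter at most some $r'$. Therefore:
\[ |\varphi^*c(a_0,\dots,a_k)|^p\leq C_1\sum_{\diam\{y_0,\dots,y_k\}\leq r'}|\varphi_{y_1}(a_1)-\varphi_{y_1}(a_0)|^p\,|c(y_0,\dots,y_k)|^p \]
Sum over all $(a_0,\dots,a_k)$ of diameter at most $r$, and use the bound on $E(\varphi_{y_1})$.
\end{proof}

\subsection{Cohomology of the stabilizers}

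\begin{prop}\label{prop:rigid}
For every $z\in\cN$, the group $P_z$ is $p$--rigid.
\end{prop}
\begin{proof}
The group $P_z$ is quasiconvex with infinite limit set, so it is finitely generated and not virtually cyclic. Write $L_z$ as a finite disjoint union of cosets $P_zx_i$. Given $v\in\cD_p(P_z)$, define $u$ on $L_z$ by $u(hx_i)=v(h)$. Then $\delta u\in C^1(L_z)$. By Lemmas~\ref{lem:saturated} and~\ref{lem:extension}, $\delta\varphi^*u=\varphi^*\delta u$ lies in $C^1(G)$. So $\varphi^*u$ is an extension of $u$ with finite energy. Proposition~\ref{prop:constant} gives $v\in\ell^p(P_z)+\R$.
\end{proof}

\begin{prop}\label{prop:higher}
For $k\geq2$, the restriction map $\Hb^k(G)\to\prod_{z\in\cN}\Hb^k(L_z)$ is injective, and its image contains each factor.
\end{prop}
\begin{proof}
Let $c\in C^k(L_z)$ be a cocycle, and let $z'\neq z$. The restriction of $\varphi^*c$ to $L_{z'}$ depends only on the restriction of $c$ to a finite subset of $L_z$. On that subset $c=\delta b$, for some finitely supported $b$. So $\varphi^*c=\delta\varphi^*b$ on $L_{z'}$, and $\varphi^*b\in C^{k-1}(G)$ because $k-1\geq1$. Thus $\varphi^*c$ restricts to $c$ on $L_z$ and to a coboundary on every other hull.

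For injectivity, let $c\in C^k(G)$ be a cocycle whose class vanishes on every $L_z$. We first show that it vanishes in $\Hb^k(\Omega_n)$. This is clear if $\Omega_n$ is finite. Otherwise, partition $\Omega_n$ into finitely many sets $Y_i$, which differ by finite sets from the distinct hulls that meet $B_n$. The class of $c|_{Y_i}$ vanishes. For each $r$, only finitely many tuples of diameter at most $r$ meet more than one $Y_i$.

Let $q_i\colon\Omega_n\to Y_i$ be the identity on $Y_i$ and constant elsewhere. Then $q_i^*$ is continuous in positive degrees, so $q_i^*(c|_{Y_i})$ is a limit of coboundaries. The cocycle $c'=c|_{\Omega_n}-\sum_iq_i^*(c|_{Y_i})$ vanishes identically on each $Y_i$. The full simplex on $\Omega_n$ has no cohomology in degrees at least two relative to the disjoint faces spanned by the $Y_i$. So $c'=\delta b$ for an alternating function $b$ that vanishes on each $Y_i$. Each seminorm of such a $b$ is a finite sum, so $b\in C^{k-1}(\Omega_n)$.

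Now let $c_n$ be the extension of $c|_{\Omega_n}$ to $G$. By Lemmas~\ref{lem:saturated} and~\ref{lem:extension}, each $c_n$ is a limit of coboundaries, and the sequence $(c_n)$ is bounded in every seminorm. It converges to $c$ pointwise, and hence weakly, as $p>1$. A closed subspace is weakly closed, so $c$ is a limit of coboundaries.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
\emph{Part 1.} Let $H\leq G$ be $p$--rigid. A regular function restricts to a function of finite energy on $H$, which must tend to a constant at infinity. So every regular function is constant on the limit set of $H$. This limit set has more than one point, so it lies in some $z\in\cN$, and $H\leq P_z$. The groups $P_z$ are $p$--rigid by Proposition~\ref{prop:rigid}, and they have pairwise finite intersections. They are therefore exactly the maximal $p$--rigid subgroups. Theorem~\ref{thm:monotone} gives the remaining claims.

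\smallskip
\emph{Part 2.} As $G$ is not $p$--rigid, $\sim_p$ has more than one class, and $Z=\p(G,\cP_p)$. Put $n=\lceil p\rceil\geq2$. For $f_1,\dots,f_n\in\cA_p$, let $\omega=\max_i\omega_0f_i$, which lies in $\ell^p(G)\subset\ell^n(G)$. If $x$ is on a ray from $1$ to $\xi$, then $|f_i(\xi)-f_i(x)|\leq\omega(x)$. So for every $k$, the set $(f_1,\dots,f_n)(\p G)$ is covered by cubes of total volume $\sum_{|x|=k}(2\omega(x))^n$. This tends to $0$ as $k\to\infty$, so the set is null.

By the Stone--Weierstrass theorem, some countable set $\mathcal F\subset\cA_p$ is dense in $C(Z)$. Lemma~\ref{lem:dimension} gives $\dim Z\leq n-1<p$.

Choose $f\in\cA_p$ that is not constant on $\p G$, and let $X_t=\{\xi\in\p G:f(\xi)=t\}$. This set separates $\p G$ for all $t$ in some open interval. Since $\cN$ is countable, for almost every $t$ the set $X_t$ meets no class in $\cN$, and so embeds in $Z$. By Fubini's theorem, for almost every $t$ all $(n-1)$--tuples from $\mathcal F$ map $X_t$ to a null set. For such $t$, Lemma~\ref{lem:dimension} gives $\dim X_t\leq n-2<p-1$.

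\smallskip
\emph{Part 3.} Let $p=2$ and $k\geq2$. Restriction in reduced group cohomology is a morphism of Hilbert $G$--modules:
\[ \Hb^k(G;\ell^2G)\longrightarrow\bigoplus_{P\in\cP_2}\Hb^k(P;\ell^2G) \]
The target has von Neumann dimension $\sum_Pb_k^{(2)}(P)$. It is the Hilbert sum of the spaces $\Hb^k(gP)$ over all cosets, which are the spaces $\Hb^k(L_z)$ for $z\in\cN$. By Proposition~\ref{prop:higher}, the map is injective with dense image. So its source and target have the same dimension.

All of the groups involved are infinite, and $b_1^{(2)}(P)=0$ for $P\in\cP_2$. Taking alternating sums gives $\chi(G)=-b_1^{(2)}(G)+\sum_P\chi(P)$.
\end{proof}

\section{Vanishing, fibering, and conformal dimension}\label{sec:applications}

\subsection{Vanishing and fibering}
A theorem of Krupski \cite{Kru} says that a homogeneous metric continuum of dimension $n$ is not separated by any closed set of dimension at most $n-2$. Together with part 2 of Theorem~\ref{thm:structure}, it yields:

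\begin{corollary}\label{cor:vanishing}
Let $n\geq2$. If no closed set of dimension at most $n-2$ separates $\p G$, then $\ell^pH^1(G)=0$ for $1<p\leq n$. In particular, this holds if $\p G$ is a homogeneous continuum of dimension $n$.
\end{corollary}

A group is \emph{cubulated} if it acts properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex. Right-angled Coxeter groups are examples. Cubulated hyperbolic groups are virtually special \cite{Ago13}, so they and their subgroups are virtually RFRS \cite{Ago08}. We use:

\begin{reftheorem*}[{Kielak \cite[Theorem~5.3]{Kie}}]
An infinite, finitely generated, virtually RFRS group virtually algebraically fibers if and only if its first $L^2$--Betti number vanishes.
\end{reftheorem*}

\begin{thm}\label{thm:fibering}
Let $G$ be a non-elementary cubulated hyperbolic group. The conjugates of the members of $\cP_2$ are the maximal non-elementary subgroups of $G$ that virtually algebraically fiber. If $G$ does not virtually algebraically fiber, then $\dim\p(G,\cP_2)\leq1$, and $\p G$ is separated by a closed totally disconnected set.

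In particular, $G$ virtually algebraically fibers if $\p G$ is a homogeneous continuum of dimension at least two, such as the Pontryagin sphere.
\end{thm}
\begin{proof}
By Kielak's theorem, a non-elementary subgroup of $G$ is $2$--rigid exactly when it virtually algebraically fibers. Apply Theorem~\ref{thm:structure} and Corollary~\ref{cor:vanishing}. The Pontryagin sphere is a two-dimensional continuum, and it is homogeneous by \cite{Jak}.
\end{proof}

\begin{remark}\label{rem:menger}
The restriction on the dimension is needed. Let $W_q$ be the right-angled Coxeter group defined by the incidence graph of the projective plane over $\mathbb F_q$. Its boundary is the Menger curve \cite[Section~6]{CDSS}. For large primes $q$, the group $W_q$ virtually algebraically fibers \cite{SZ}. The group $W_2$ does not, since its Davis complex is two-dimensional and $\chi(W_2)=1-\frac{14}2+\frac{21}4<0$.
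\end{remark}

\subsection{Conformal dimension}
Here $\Confdim$ denotes Ahlfors regular conformal dimension. For one-ended $G$, Bourdon and Kleiner \cite{BK15} showed that $\Confdim(\p G)$ is the infimum of those $p$ for which the continuous functions on $\Gb$ of finite $p$--energy separate the points of $\p G$.

\begin{corollary}\label{cor:confdim}
If $G$ is a one-ended hyperbolic group, then, with the convention $\sup\emptyset=1$:
\[ \Confdim(\p G)=\sup\{p>1: G\text{ has a quasiconvex $p$--rigid subgroup}\} \]
If $G$ is also cubulated and $\Confdim(\p G)>2$, then $G$ has a non-elementary quasiconvex subgroup that algebraically fibers.
\end{corollary}
\begin{proof}
If $\cP_p$ is empty, then regular functions separate the points of $\p G$. If it is not empty, then by Proposition~\ref{prop:constant} every continuous function of finite energy is constant on each $z\in\cN$. Separation of points persists when $p$ increases. Hence $\cP_p$ is nonempty for $1<p<\Confdim(\p G)$ and empty for $p>\Confdim(\p G)$. The last claim follows from Theorem~\ref{thm:fibering}.
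\end{proof}

\begin{thebibliography}{LMSSW}

\bibitem[Ada]{Ada} S.~Adams, \emph{Trees and amenable equivalence relations}, Ergodic Theory Dynam. Systems \textbf{10} (1990).

\bibitem[Ago08]{Ago08} I.~Agol, \emph{Criteria for virtual fibering}, J. Topol. \textbf{1} (2008).

\bibitem[Ago13]{Ago13} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves, and J.~Manning, Doc. Math. \textbf{18} (2013).

\bibitem[BV]{BV} M.~Bekka and A.~Valette, \emph{Group cohomology, harmonic functions and the first $L^2$-Betti number}, Potential Anal. \textbf{6} (1997).

\bibitem[BLPS]{BLPS} I.~Benjamini, R.~Lyons, Y.~Peres, and O.~Schramm, \emph{Group-invariant percolation on graphs}, Geom. Funct. Anal. \textbf{9} (1999).

\bibitem[Bou]{Bou} M.~Bourdon, \emph{Cohomologie $\ell_p$ et produits amalgam\'es}, Geom. Dedicata \textbf{107} (2004).

\bibitem[BK13]{BK13} M.~Bourdon and B.~Kleiner, \emph{Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups}, Groups Geom. Dyn. \textbf{7} (2013).

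\bibitem[BK15]{BK15} M.~Bourdon and B.~Kleiner, \emph{Some applications of $\ell_p$-cohomology to boundaries of Gromov hyperbolic spaces}, Groups Geom. Dyn. \textbf{9} (2015).

\bibitem[BP]{BP} M.~Bourdon and H.~Pajot, \emph{Cohomologie $\ell_p$ et espaces de Besov}, J. Reine Angew. Math. \textbf{558} (2003).

\bibitem[BR]{BR} M.~Bourdon and B.~R\'emy, \emph{Quasi-isometric invariance of continuous group $L^p$-cohomology, and first applications to vanishings}, Ann. H. Lebesgue \textbf{3} (2020).

\bibitem[Bow]{Bow} B.~H. Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. \textbf{22} (2012).

\bibitem[CDSS]{CDSS} C.~H. Cashen, P.~Dani, K.~Schreve, and E.~Stark, \emph{Conformal dimension bounds, Pontryagin sphere boundaries, and algebraic fibering of right-angled Coxeter groups}, Int. Math. Res. Not. IMRN (2026), no.~14, rnag144.

\bibitem[CDP]{CDP} M.~Coornaert, T.~Delzant, and A.~Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

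\bibitem[Eng]{Eng} R.~Engelking, \emph{Dimension theory}, North-Holland, 1978.

\bibitem[IMN]{IMN} G.~Italiano, M.~Migliorini, and A.~Ng, \emph{Improved algebraic fibrations of high-dimensional hyperbolic groups}, arXiv:2606.05091.

\bibitem[Jak]{Jak} W.~Jakobsche, \emph{Homogeneous cohomology manifolds which are inverse limits}, Fund. Math. \textbf{137} (1991).

\bibitem[JNW]{JNW} K.~Jankiewicz, S.~Norin, and D.~T. Wise, \emph{Virtually fibering right-angled Coxeter groups}, J. Inst. Math. Jussieu \textbf{20} (2021).

\bibitem[KV]{KV} V.~A. Kaimanovich and A.~M. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. \textbf{11} (1983).

\bibitem[Kie]{Kie} D.~Kielak, \emph{Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. \textbf{33} (2020).

\bibitem[Kru]{Kru} P.~Krupski, \emph{Homogeneity and Cantor manifolds}, Proc. Amer. Math. Soc. \textbf{109} (1990).

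\bibitem[LMSSW]{LMSSW} J.-F. Lafont, B.~Minemyer, G.~Sorcar, M.~Stover, and J.~Wells, \emph{High-dimensional hyperbolic Coxeter groups that virtually fiber}, preprint, 2025.

\bibitem[L\"uc]{Luc} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[MS]{MS} V.~D. Milman and G.~Schechtman, \emph{Asymptotic theory of finite dimensional normed spaces}, Lecture Notes in Math. 1200, Springer, 1986.

\bibitem[OAI]{OAI} OpenAI, \emph{The Singer conjecture in dimension four}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem[Pan]{Pan} P.~Pansu, \emph{Cohomologie $L^p$ et pincement}, Comment. Math. Helv. \textbf{83} (2008).

\bibitem[PT]{PT} J.~Peterson and A.~Thom, \emph{Group cocycles and the ring of affiliated operators}, Invent. Math. \textbf{185} (2011).

\bibitem[SZ]{SZ} E.~Schesler and M.~C.~B. Zaremsky, \emph{Random subcomplexes of finite buildings, and fibering of commutator subgroups of right-angled Coxeter groups}, J. Topol. \textbf{16} (2023).

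\bibitem[Tra]{Tra} H.~C. Tran, \emph{Relations between various boundaries of relatively hyperbolic groups}, Internat. J. Algebra Comput. \textbf{23} (2013).

\end{thebibliography}
\end{document}
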